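\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\real}{{\mathbb R}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{\mathbf G}_m}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\veff}{\mathrm{SH}^{\mathrm{veff}}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sU}{{\mathscr U}}
\newcommand{\sW}{{\mathscr W}}
\newcommand{\sX}{{\mathscr X}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\etop}{\eta_{\mathrm{top}}}
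\newcommand{\et}{\text{\'et}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf The higher non-stable $\aone$-homotopy sheaves of $SL_n$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Asok--Fasel exact sequence for the first non-stable $\aone$-homotopy sheaf of $SL_n$ to all degrees. Over a non-exceptional field, for instance one of positive characteristic or one containing $\sqrt{-1}$, the sheaf $\bpi_i^{\aone}(BSL_n)$ is an extension of the weight $\leq n$ quotient of Quillen's $K_i$ by a sheaf of finite exponent, and the extension splits on fields. Over an arbitrary field the sequence is exact away from $2$, and we show that it can fail at $2$. In characteristic $0$ we compute the second non-stable sheaf over non-exceptional fields, and we classify oriented vector bundles of rank $d-2$ on the split quadric of dimension $2d-1\geq 9$ over all fields.
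\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}

Oriented vector bundles on a smooth affine variety are classified by $\aone$-homotopy classes of maps to $BSL_n$ \cite{Mor12,AHW18}, so their study leads to the sheaves $\bpi_i^{\aone}(BSL_n)$. For $2\leq i<n$ these are the Quillen K-theory sheaves $\K^Q_i$. Asok and Fasel \cite[Theorem 1]{AF14} treated the degree $i=n$. Over a perfect field of characteristic different from $2$, they showed that $\bpi_n^{\aone}(BSL_n)$ is an extension of $\K^Q_n$ by a sheaf $\mathbf S_{n+1}$ if $n$ is odd, and by $\mathbf T_{n+1}=\mathbf S_{n+1}\times_{\K^M_{n+1}/2}\mathbf I^{n+1}$ if $n$ is even. Here $\mathbf S_{n+1}$ is the cokernel of Suslin's map $\K^Q_{n+1}\to\K^M_{n+1}$. It is a quotient of $\K^M_{n+1}/n!$, and equality is a conjecture of Suslin \cite{Sus84a}; see \cite{AFW20,Ron23} for the cases $n\leq 4$.

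For $i>n$ the map to $\K^Q_i$ is no longer surjective, and the first task is to say which quotient of $\K^Q_i$ should replace it. Rationally, and over fields that are not formally real, this was done by Asok, Fasel and Hopkins \cite{AFH22}. Integrally, Liu and Yang \cite{LY26} studied the degree $i=n+1$ and obtained exact sequences in which the image of Suslin's map remains an unknown. Our aim is an integral statement valid for all $i$ and $n$.

We call a field \emph{basic} if it is finite or of the form $\Q(\xi-\xi^{-1})$, with $\xi$ a root of unity of order $2^\nu\geq 4$. We call it \emph{non-exceptional} if it contains a basic field. Thus all fields of positive characteristic, including $2$, and all fields containing $\sqrt{-1}$ or $\sqrt{-2}$ are non-exceptional. Let $\sW_j=\Omega^\infty f_jKGL$ be the $j$-th stage of the slice tower of K-theory, and let $F^j\K^Q_i$ be the image of $\bpi_i^{\aone}(\sW_j)$ in $\K^Q_i$; this is the motivic filtration. Put
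\[
\sU_n=BSL_n\times_{BSL}\sW_{n+1},\qquad \bU_{i,n}=\bpi_i^{\aone}(\sU_n).
\]

\begin{thmintro}[See Theorem \ref{thm:main}]\label{intro:main}
Suppose $k$ is non-exceptional. For all $n\geq 2$ and $i\geq 2$ there is a short exact sequence of strictly $\aone$-invariant sheaves
\begin{equation}\label{eq:main}
0\longrightarrow \bU_{i,n}\longrightarrow\bpi_i^{\aone}(BSL_n)\longrightarrow \K^Q_i/F^{n+1}\K^Q_i\longrightarrow 0,
\end{equation}
and $\bU_{i,n}$ has finite exponent. The sequence splits on every field extension $L/k$, and
\[
\bpi_i^{\aone}(BSL_n)(L)\cong \bU_{i,n}(L)\oplus\bigoplus_{j=2}^nH^{2j-i}(L,\Z(j)).
\]
\end{thmintro}

\begin{remintro}
For $i=n$ this is the sequence of Asok and Fasel. The splitting is not natural, as one sees from $\K^{MW}_2\to\K^M_2$. For $i=n+1$, surjectivity amounts to Suslin's conjecture for the fields in question. In general it implies that the image of every Chern class $c_j:K_i(L)\to H^{2j-i}(L,\Z(j))$ consists exactly of the multiples of $(j-1)!$ (Corollary \ref{cor:chern}).
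\end{remintro}

The hypothesis on $k$ matters for exactness only at the prime $2$. There it cannot be removed, nor replaced by the condition that $k$ is not formally real.

\begin{thmintro}[See Theorem \ref{thm:odd} and Propositions \ref{prop:level8} and \ref{prop:real}]\label{intro:exc}
Over any field, \eqref{eq:main} is exact after inverting $2$. Its right-hand map is not surjective for $(i,n)=(5,3)$ over the function field of the $\Q$-quadric $x_1^2+\cdots+x_7^2+2=0$, nor for $(i,n)=(9,5)$ over any subfield of $\real$.
\end{thmintro}

Theorem \ref{intro:main} in degrees $n+1$ and $n+2$ allows us to compute the second non-stable sheaf. The answer involves the following classical groups \cite{Ker60,Mat61}, where $n\geq 3$:
\[
\begin{array}{c|ccc}
 & \pi_{2n+1}(U(n)) & \pi_{2n+2}(U(n)) & \pi_{2n+3}(U(n))\\ \hline
n\text{ even} & \Z/2 & \Z/(n+1)!\oplus\Z/2 & \Z/\gcd(24,n)\\
n\text{ odd} & 0 & \Z/\tfrac12(n+1)! & \Z/\tfrac12\gcd(24,n+3).
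\end{array}
\]
Write $\K^{\mathrm{ind}}_{m}$ for the cokernel of $\K^M_m\to\K^Q_m$, and $\mathcal H^n_{\et}$ for sheafified \'etale cohomology.

\begin{thmintro}[See Theorem \ref{thm:second}]\label{intro:second}
Suppose $k$ is non-exceptional of characteristic $0$ and $n\geq3$. Then $\bpi_{n+1}^{\aone}(BSL_n)$ has a decreasing filtration whose successive quotients are
\[
\K^{\mathrm{ind}}_{n+1},\qquad \mathcal H^n_{\et}(\mu_{n!}^{\otimes (n+1)}),\qquad \K^M_{n+s}\otimes\pi_{2n+s}(U(n))\quad(s=1,2,3).
\]
\end{thmintro}

Let $Q_{2d-1}$ be the quadric $\sum_{i=1}^dx_iy_i=1$, and let $\mathscr V^o_n(X)$ be the set of isomorphism classes of oriented rank $n$ bundles on $X$. Bundles of rank $\geq d-1$ on $Q_{2d-1}$ are classified in \cite{AF14}, as are those of rank $2$ on $Q_7$. Over $\cplx$, rank $d-2$ is treated in \cite[Theorem C]{LY26}; see also the realization theorems of \cite{GW25}. Over other fields an arithmetic term appears.

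\begin{thmintro}[See Theorem \ref{thm:bundles}]
If $k$ is any field of characteristic $0$ and $n\geq 3$, there is an exact sequence
\[
0\longrightarrow k^\times\otimes\pi_{2n+3}(U(n))\longrightarrow\mathscr V^o_n(Q_{2n+3})\longrightarrow\pi_{2n+2}(U(n))\longrightarrow0.
\]
\end{thmintro}

To prove Theorem \ref{intro:main}, we lift motivic cohomology classes with finite coefficients to the unstable spheres $S^{2j,j}$, and map these spheres to $BSL_j$. That Galois cohomology is generated by transfers from cyclotomic extensions is an idea of Merkurjev and Kahn \cite{Mer83,Kah93}, and Kahn obtained a splitting of K-theory with finite coefficients in \cite{Kah02}. Stable lifts of Bott elements to the sphere were studied in \cite{BEO}. We desuspend them with the Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH} in characteristic $0$, and use Friedlander's theorem on finite groups of Lie type otherwise. We do not compute $\bU_{i,n}$ for $i>n+1$, and we do not determine exactly which exceptional fields satisfy the conclusion of Theorem \ref{intro:main}.

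\section{Preliminaries}
This section fixes notation and states the results we quote. It ends with a proof that the sheaves $\bU_{i,n}$ have finite exponent.

\subsubsection*{Notation}
All our objects are defined over the prime field and are compatible with extension of the base field, so in proofs we take $k$ perfect. A \emph{space} is a pointed $\aone$-local Nisnevich sheaf of spaces, and a \emph{sheaf} is a strictly $\aone$-invariant sheaf of abelian groups. We abbreviate $\bpi_i^{\aone}$ to $\bpi_i$. We put $S^{m,w}=S^{m-w}\wedge\gm^{\wedge w}$ and $\sS_j={\mathbb A}^j\setminus0\simeq S^{2j-1,j}$.

We use the following results of \cite{Mor12} without comment. Sheaves form an abelian category in which exactness is detected on finitely generated field extensions. Contraction is exact, and $\bpi_{i,w}(\sX)=\bpi_i(\sX)_{-w}$. We have $\bpi_{j-1}(\sS_j)=\bpi_j(S^{2j,j})=\K^{MW}_j$ for $j\geq2$. For $w\geq1$, morphisms $\K^{MW}_w\to\mathbf A$ correspond to elements of $\mathbf A_{-w}(k)$, which we call \emph{classes of weight $w$}. If $\mathbf A_{-1}=0$, restriction to a dense open subscheme is bijective on sections of $\mathbf A$, by the Rost--Schmid resolution. We write $h=\langle1,-1\rangle$, and $\rho$ for the class of $-1$ in degree $1$.

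Let $\bH^a(j)$ and $\bH^a_N(j)$ be the cohomology sheaves of $\Z(j)$ and $\Z/N(j)$, and put $\sK_j=K(\Z(j),2j)$, so that $\bpi_i(\sK_j)=\bH^{2j-i}(j)$. These sheaves vanish for $a>j$, and contraction lowers $a$ and $j$ by one. If $N$ is invertible and $a\leq j$, then $\bH^a_N(j)=\mathcal H^a_{\et}(\mu_N^{\otimes j})$ \cite{Voe11}. If $N$ is a power of the characteristic, then $\bH^a_N(j)=0$ for $a\neq j$ \cite{GL00}.

Let $M^i=S^{i-1}\cup_Ne^i$. For a simply connected topological space $T$, the set $\pi_i(T;\Z/N)=[M^i,T]$ is an extension of the $N$-torsion subgroup $\pi_{i-1}(T)[N]$ by $\pi_i(T)/N$. It is a group for $i\geq3$.

\begin{lem}\label{lem:basic}
Let $k_0$ be basic. Then $k_0(\mu_N)/k_0$ is cyclic for every prime power $N$ invertible in $k_0$, and $\{-1,-1\}=0$ in $K_2(k_0)$. In particular $4=0$ in $W(k_0)$.
\end{lem}

\begin{proof}
This is clear for finite fields, so let $k_0=\Q(\xi-\xi^{-1})$. The image of the $2$-adic cyclotomic character does not contain $-1$, hence is procyclic; at odd primes there is nothing to prove. If $\xi$ has order $4$, then $\{-1,-1\}=2\{-1,\xi\}=0$. Otherwise $-(\xi-\xi^{-1})^2$ is the norm of $1-\xi^2$ from $k_0(\xi)$. Since $-1$ is a power of $\xi^2$, we have $\{-1,1-\xi^2\}=0$, and the projection formula applies.
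\end{proof}

\subsubsection*{Weak cellularity and slices}
Let $\veff$ be the category of very effective spectra and put $Q=\Omega^\infty\Sigma^\infty$. For $m>w$, let $O(S^{m,w})$ be the class of weakly $S^{m,w}$-cellular spaces. It contains $S^{m,w}$, and we need two further properties from \cite[\S\S3, 6]{ABH}.
\begin{itemize}
\item[(C1)] Spaces in $O(S^{m,w})$ are $(m-w-1)$-connected. The functors $\Sigma^\infty$ and $\Omega^\infty$ carry $O(S^{m,w})$ and $\Sigma^{m,w}\veff$ into one another. The class is closed under colimits and under extensions in fiber sequences. A map to a connected space whose fiber lies in it is an isomorphism on motivic cohomology of weight $<w$.
\item[(C2)] In characteristic $0$, if $\sX\in O(S^{m,w})$ with $w\geq2$ and $m-w\geq2$, then the fiber of $\sX\to Q\sX$ lies in $O(S^{a,2w})$, where $a=\min(2m-1,m+2w-1)$.
\end{itemize}
Iterating (C2), we obtain fiber sequences
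\begin{equation}\label{eq:tower}
\sX_{s+1}\longrightarrow\sX_s\longrightarrow Q\sX_s,\qquad \sX_0=\sX,\quad \sX_s\in O(S^{m+s,w}).
\end{equation}

Recall that $s_0\one=H\Z$ and $s_jKGL=\Sigma^{2j,j}H\Z$ \cite{Lev08}, and that $f_j\one\in\Sigma^{j,j}\veff$ and $f_jKGL\in\Sigma^{2j,j}\veff$. In characteristic $0$ we have $s_1\one=\Sigma^{1,1}H\Z/2$ \cite{RSO19}. Moreover the unit factors as $\one\to\widetilde H\Z\to H\Z$, where the fiber $J$ of the first map lies in $\Sigma\veff$ and the fiber of the second is the homotopy module $\mathbf I^{*+1}$ \cite{Bac17}.

\subsubsection*{The weight tower}
We have $\sW_2=BSL$ and fiber sequences $\sW_{j+1}\to\sW_j\xrightarrow{\pr_j}\sK_j$. Put $\sP_n=\Omega^\infty(f_2KGL/f_{n+1}KGL)$. There are then fiber sequences
\begin{equation}\label{eq:U}
\sU_n\longrightarrow BSL_n\longrightarrow\sP_n,\qquad SL/SL_n\longrightarrow\sU_n\longrightarrow\sW_{n+1}.
\end{equation}
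The space $SL/SL_n$ is built by extensions from the $\sS_j$ with $j>n$, so both it and $\sU_n$ lie in $O(S^{2n+1,n+1})$.

The Bott class is a map $\beta^j:S^{2j,j}\to\sW_j$, and $\pr_j\circ\beta^j$ is the fundamental class. Since $SL/SL_j$ is $(j-1)$-connected, the composite $S^{2j,j}\to BSL$ lifts to $BSL_j$. Suslin's matrices give an explicit lift, up to sign \cite[\S3]{AF14}.

\begin{lem}\label{lem:chern}
On $\sW_j$ we have $c_t=0$ for $2\leq t<j$, and $c_j=\pm(j-1)!\,\pr_j$.
\end{lem}

\begin{proof}
By (C1) the reduced motive of $\sW_j$ is $j$-effective, which gives the first claim. Since $\bH^a(j)_{-j}=0$ for $a<j$, it also gives
\[
\widetilde H^{2j}(\sW_j,\Z(j))=\widetilde H^j(\sW_j,\K^M_j)=\operatorname{Hom}(\K^M_j,\K^M_j)=\Z.
\]
This group is generated by $\pr_j$ and detected on $\beta^j$, where $c_j$ takes the value $\pm(j-1)!$.
\end{proof}

Call a morphism of sheaves an \emph{isogeny} if its kernel and cokernel have finite exponent.

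\begin{prop}\label{prop:exponent}
Suppose $-1$ is a sum of squares in $k$. Then $\bU_{i,n}$ has finite exponent, and for $j\geq2$ the fundamental class $\sS_j\to\Omega\sK_j$ induces isogenies on all homotopy sheaves.
\end{prop}

\begin{proof}
Lemma \ref{lem:chern}, the five lemma and descending induction on $j$ show that
\[
(c_t)_{t\geq j}:\bpi_i(\sW_j)\longrightarrow\bigoplus_{t\geq j}\bH^{2t-i}(t)
\]
is an isogeny. Comparing $j=2$ with $j=n+1$, we see that $\K^Q_i\to\bpi_i(\sP_n)$ agrees, up to isogeny, with $(c_t)_{t\leq n}$. It therefore suffices to prove that $c:BSL_n\to\prod_{t=2}^n\sK_t$ induces isogenies. The assertion on $\sS_j$ then follows from the five lemma, because $c_j$ restricts to the fundamental class on the fiber $\sS_j$ of $BSL_{j-1}\to BSL_j$.

The fundamental class of $\sS_j$ is a rational equivalence \cite[\S5]{AFH22}. By induction on $n$, so is $u=\Omega c:SL_n\to G=\prod_{t=2}^n\Omega\sK_t$. Hence $u$ induces an equivalence between the telescopes of the power maps of $SL_n$ and of $G$. Smooth schemes are compact. So for a pointed smooth scheme $X$, every element of $[X,G]$ has a multiple in the image of $u$, and two elements of $[X,SL_n]$ with the same image have equal $d$-th powers for some $d\geq1$.

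Fix $m>\max(i,n)$, and let $u':SL_m\to G$ be given by $c_2,\dots,c_n$. Taking $X=SL_m$ and then $X=SL_n$, we find $x:SL_m\to SL_n$ and $d\geq1$ such that $u\circ x=d\,u'$ and $x|_{SL_n}$ is the $d$-th power map. Now $\bpi_i(BSL_m)=\K^Q_i$. The first identity shows that the cokernel of $\bpi_i(c)$ has finite exponent. The second shows that $d$ kills the kernel of $\bpi_i(BSL_n)\to\K^Q_i$. Since $c_t$ vanishes on $BSL_n$ for $t>n$, the kernel of $\bpi_i(c)$ maps into the kernel of the isogeny $(c_t)_{t\geq2}$ on $\K^Q_i$. It too has finite exponent.
\end{proof}

\section{The non-stable homotopy sheaves of $SL_n$}
The goal of this section is Theorem \ref{intro:main}. We first reduce the problem of lifting motivic cohomology classes to spheres to the case of classes of degree $0$, and then construct lifts of these.

\subsubsection*{A vanishing criterion}

\begin{lem}\label{lem:generation}
Suppose $k$ is basic, $N$ is a power of a prime $p$ invertible in $k$, and $0\leq a\leq j$. If $\mathbf C$ is a quotient of $\bH^a_N(j)$ with $\mathbf C_{-a}=0$, then $\mathbf C=0$.
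\end{lem}

\begin{proof}
We use induction on $a$, so we may assume $a\geq1$ and $\mathbf C_{-1}=0$. Let $\Gamma$ be the cyclic group $\operatorname{Gal}(k(\mu_N)/k)$ and let $A=\mu_N^{\otimes(j-a)}$. Choose an exact sequence $0\to P_1\to P_0\to A\to0$ in which $P_0$ is a permutation lattice and $P_0^H\to A^H$ is onto for every subgroup $H\subset\Gamma$. Then $H^1(H,P_1)=0$ for all $H$. By the theorem of Endo and Miyata \cite{EM75}, such a lattice over a cyclic group is a direct summand of a permutation lattice.

Let $L/k$ be a field extension. Shapiro's lemma and the generalized Hilbert theorem 90 \cite{Voe11} give $H^{a+1}_{\et}(L,P_1\otimes\Z_{(p)}(a))=0$. Hence
\[
H^a_{\et}(L,P_0\otimes\Z_{(p)}(a))\longrightarrow H^a_{\et}(L,\mu_N^{\otimes j})
\]
is onto. Its source is a sum of groups $K^M_a(L\otimes_kl)_{(p)}$ with $l/k$ finite. So $\bH^a_N(j)(L)$ is generated by elements
\[
\operatorname{cor}_{L\otimes l/L}\bigl(b\cup(u_1)\cup\cdots\cup(u_a)\bigr),\qquad b\in H^0(l,A),\quad u_s\in(L\otimes_kl)^\times.
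\]
For fixed $l$ and $b$, these are the values at $L$-points of one section of $\bH^a_N(j)$ over the torus $T=(R_{l/k}\gm)^a$, and this section vanishes at $1\in T(k)$. Since $T$ is open in an affine space and $\mathbf C_{-1}=0$, we have $\mathbf C(T)=\mathbf C(k)$. Thus the section maps to zero in $\mathbf C$, and $\mathbf C(L)=0$.
\end{proof}

\subsubsection*{Unstable Bott elements}
The next estimate is in the spirit of \cite{Lev13,BEO}.

\begin{lem}\label{lem:vanishing}
Let $l$ be a totally imaginary number field and $w\geq2$. If $E\in\Sigma^{m,w}\veff$ over $l$, then $\bpi_i(E/N)(l)=0$ for $i<m-2$. If $\sX\in O(S^{m,w})$ and $m-w\geq2$, then $\pi_i(\sX(l);\Z/N)$ is trivial for $2\leq i<m-2$.
\end{lem}

\begin{proof}
The second claim follows from the first by \eqref{eq:tower}, as the connectivity of $\sX_s$ tends to infinity. For very effective $E$, let $\Gamma(E)$ be the spectrum of sections of $\Sigma^{w,w}E/N$ over $l$. We must show that $\Gamma(E)$ is $(w-2)$-connective.

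Let $Z$ be smooth and projective of dimension $d$. Since $\operatorname{cd}(l)\leq2$, the function fields of \'etale $Z$-schemes have cohomological dimension at most $d+w$. So on $Z$, motivic and \'etale cohomology with coefficients in $\Z/N(d+w)$ agree, and $\mathbf I^{d+w+1}$ vanishes. By duality,
\[
\Gamma(H\Z\wedge Z_+)\xrightarrow{\ \sim\ }R\Gamma_{\et}\bigl(l,C_*^{\et}(Z_{\bar l},\mu_N^{\otimes w})\bigr)[w],\qquad \Gamma(\mathbf I^{*+1}\wedge Z_+)=0.
\]
Resolution of singularities and homotopy purity extend both statements to all smooth $Z$, by induction on the dimension for all $w\geq2$ at once. Hence $\Gamma(\widetilde H\Z\wedge E)$ is $(w-2)$-connective for $E=\Sigma^\infty Z_+$, and so for all very effective $E$. Finally, $\Gamma(J^{\wedge s}\wedge E)$ is $s$-connective, and the cofiber of $J^{\wedge s}\wedge E\to E$ is an iterated extension of the spectra $\widetilde H\Z\wedge J^{\wedge t}\wedge E$.
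\end{proof}

\begin{lem}\label{lem:bott}
Let $l$ be a finite extension of a basic field, and let $N$ be a power of a prime $p$ invertible in $l$. Suppose $r\geq1$, $a\geq0$ and $j=r+a\geq2$. Then every element of
\[
H^0(l,\Z/N(r))=[M^{2r}\wedge S^{2a,a},\sK_j]_l
\]
lifts to $S^{2j,j}$.
\end{lem}

\begin{proof}
\emph{Case 1: $r=1$.} The Bockstein identifies the group with $\mu_N(l)$. It suffices to lift each $\zeta\in\mu_N(l)$ to an $N$-torsion element of
\[
\bpi_{j,j-1}(S^{2j,j})(l)=K^{MW}_1(l)\subset l^\times\times W(l).
\]
If $N$ is odd, write $\zeta=\omega^2$ with $\omega^N=1$ and take $h[\omega]$. If $N$ is even, take $[\zeta]$. This works because $4=0$ in $W(l)$: either $4\mid N$, or $\zeta=\pm1$ and $[\zeta]$ maps to $2W(l)$.

For $r\geq2$ it is enough to treat $a=0$ and then suspend.

\emph{Case 2: $r\geq2$ and $l$ is a number field.} We first lift stably. By Lemma \ref{lem:vanishing}, $\bpi_{2r-1}(\Sigma^{2r,r}f_2\one/N)(l)=0$. So the obstruction is detected in $\bpi_{2r-1}(\Sigma^{2r,r}s_1\one/N)(l)$. This group is zero for odd $N$. For even $N$ it is $H^2(l,\Z/2(r+1))$, compatibly with the reduction $\one/N\to\one/2$. We may therefore take $N=2$ and the class to be $\tau^r$.

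The obstruction is then $\theta(\tau^r)$ for a bistable operation $\theta$ of bidegree $(2,1)$ that does not depend on $r$. By \cite{Voe03,Voe10}, $\theta=\epsilon Sq^2+c\,Sq^1$ with $\epsilon\in\Z/2$ and $c\in l^\times/2$, so
\[
\theta(\tau^r)=\Bigl(\epsilon\tbinom r2\rho^2+rc\rho\Bigr)\tau^{r-1}.
\]
We have $\rho^2=0$ by Lemma \ref{lem:basic}, and $c\rho=\theta(\tau)=0$ by Case 1. Thus the class lifts to $QS^{2r,r}$. The fiber $\sX$ of $S^{2r,r}\to QS^{2r,r}$ lies in $O(S^{4r-1,2r})$. As $2r-1<4r-3$, Lemma \ref{lem:vanishing} shows that $\pi_{2r-1}(\sX(l);\Z/N)$ is trivial, so the lift desuspends.

\emph{Case 3: $r\geq2$ and $l={\mathbb F}_q$.} The only non-zero group $H^*(l,\Z(r))$ is $H^1=\Z/(q^r-1)$. Let $p^v$ be the order of its $p$-part; we may assume $v\geq1$. As in Case 1, it suffices to find a subgroup of $\bpi_{2r-2}(\sS_r)(l)$ mapping isomorphically onto this $p$-part.

Let $B_r$ be the $p$-completed classifying space of the finite group $SL_r(l)$. By Friedlander's theorem \cite[Theorem 12.2]{Fri82}, the natural map from $B_r$ to the homotopy fixed points of Frobenius on the $p$-completed \'etale homotopy type of $BSL_{r,\bar l}$ is an equivalence. The fiber $\Phi$ of $B_{r-1}\to B_r$ is therefore the homotopy fixed point space of a self-map of degree $q^r$ of the $p$-complete sphere $S^{2r-1}$. Consider the fibration $\Omega S^{2r-1}\to\Phi\to S^{2r-1}$. It shows that $\Phi$ is $(2r-3)$-connected with $\pi_{2r-2}(\Phi)=\Z/p^v$. Since the transgression $q^r-1$ vanishes modulo $p$, it also shows that the fundamental class pulls back to a non-zero class $\gamma\in H^{2r-1}(\Phi,\Z/p)$.

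The constant simplicial scheme attached to $SL_r(l)$ maps to the motivic space $BSL_r$. Take sections over $l$, localize at $p$ and pass to fibers. This gives the first of the maps
\[
\Phi\longrightarrow\sS_r(l)_{(p)}\longrightarrow\Omega\sK_r(l)_{(p)}\longrightarrow K(\Z/p(r),2r-1)(\bar l).
\]
The third space is $K(\Z/p^v,2r-2)$ and the fourth is $K(\Z/p,2r-1)$. The composite is $\gamma$ up to a unit, because both are the restriction to $\Phi$ of the \'etale class $c_r$ of the pair $(BSL_r,BSL_{r-1})$. The last map is additive, so the class of the first two in $H^{2r-2}(\Phi,\Z/p^v)=\operatorname{End}(\Z/p^v)$ is not divisible by $p$. It is therefore an automorphism, and the image of $\pi_{2r-2}(\Phi)$ is the required subgroup.
\end{proof}

\begin{prop}\label{prop:hurewicz}
If $L$ is non-exceptional, then for all $j\geq2$, $i\geq3$ and $N\geq1$ the Hurewicz map
\[
\pi_i(S^{2j,j}(L);\Z/N)\longrightarrow H^{2j-i}(L,\Z/N(j))
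\]
is surjective.
\end{prop}

\begin{proof}
Work over a basic field $k$, take $N$ to be a prime power, and put $a=2j-i$. If $a=j$, use the surjection $\K^{MW}_j\to\K^M_j$. Otherwise the target vanishes unless $N$ is invertible and $0\leq a<j$. The cokernel is then the value on $L$ of the sheaf
\[
\mathbf C=\operatorname{coker}\bigl(\bpi_{i-1}(S^{2j,j})[N]\longrightarrow\bH^a_N(j)/\operatorname{im}\bpi_i(S^{2j,j})\bigr).
\]
Its contraction $\mathbf C_{-a}$ is a quotient of $\bH^0_N(j-a)$. Every section of the latter over a field is defined over a finite extension of $k$. So $\mathbf C_{-a}=0$ by Lemma \ref{lem:bott}, and $\mathbf C=0$ by Lemma \ref{lem:generation}.
\end{proof}

\subsubsection*{The exact sequence}

\begin{thm}\label{thm:main}
If $L$ is non-exceptional, then $\bpi_i(BSL_n)(L)\to\bpi_i(\sP_n)(L)$ is split surjective for all $i,n\geq2$. Consequently Theorem \ref{intro:main} holds.
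\end{thm}

\begin{proof}
We first show that, for $i\geq3$ and every $N$, the map
\begin{equation}\label{eq:modN}
\pi_i(BSL_n(L);\Z/N)\longrightarrow\pi_i(\sP_n(L);\Z/N)
\end{equation}
is onto. Here $BSL_n(L)$ denotes the sections of the motivic space. Suppose that an element $x$ of the target comes from $f_jKGL/f_{n+1}KGL$, where $2\leq j\leq n$. By Proposition \ref{prop:hurewicz}, the image of its preimage in $H^{2j-i}(L,\Z/N(j))$ lifts to some $y\in\pi_i(S^{2j,j}(L);\Z/N)$. Then $\beta^jy$ comes from $BSL_j$, and $x-\beta^jy$ comes from $f_{j+1}KGL/f_{n+1}KGL$. Descending induction on $j$ proves the claim.

Now let $x\in\bpi_i(\sP_n)(L)$ with $i\geq3$, and let $\partial x\in\bU_{i-1,n}(L)$ be its boundary in \eqref{eq:U}. By \eqref{eq:modN}, $\partial x$ is divisible by every $N$. By Proposition \ref{prop:exponent}, $\partial x=0$. The boundary also vanishes for $i=2$, since $\sU_n$ is simply connected. We obtain exact sequences
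\[
0\longrightarrow\bU_{i,n}\longrightarrow\bpi_i(BSL_n)\longrightarrow\bpi_i(\sP_n)\longrightarrow0.
\]
The surjection factors through $\K^Q_i$, so $\bpi_i(\sP_n)=\K^Q_i/F^{n+1}\K^Q_i$.

By \eqref{eq:modN} in degree $i+1$, every $N$-torsion element of $\bpi_i(\sP_n)(L)$ lifts to an $N$-torsion element. Thus $\bU_{i,n}(L)$ is a pure subgroup of finite exponent, and such a subgroup of an abelian group is a direct summand. Finally, the split surjection from $\bpi_i(BSL_{n-1})(L)$ to $\bpi_i(\sP_{n-1})(L)$ factors through $\bpi_i(\sP_n)(L)$. Hence
\[
\bpi_i(\sP_n)(L)\cong\bpi_i(\sP_{n-1})(L)\oplus H^{2n-i}(L,\Z(n)),
\]
and the direct sum decomposition follows by induction.
\end{proof}

\begin{cor}\label{cor:chern}
If $L$ is non-exceptional and $i,j\geq2$, then $c_j(K_i(L))=(j-1)!\,H^{2j-i}(L,\Z(j))$.
\end{cor}

\begin{proof}
The group $K_i(L)$ is the sum of $F^jK_i(L)$ and the image of $\bpi_i(BSL_{j-1})(L)$, on which $c_j$ vanishes. The theorem also shows that $\pr_j$ is onto on $\bpi_i$. Now apply Lemma \ref{lem:chern}.
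\end{proof}

\begin{rem}
Suslin's map vanishes on the image of $\bpi_{n+1}(BSL_n)$, and it is multiplication by $\pm n!$ on $\K^M_{n+1}=\bpi_{n+1}(\sW_{n+1})$ \cite[\S3]{AF14}. The case $i=n+1$ of the theorem therefore gives $\mathbf S_{n+1}=\K^M_{n+1}/n!$ over non-exceptional fields.
\end{rem}

\section{Exceptional fields}
In this section we prove Theorem \ref{intro:exc}. Away from $2$ we descend from $\Q(\sqrt{-1})$; this takes some work, because we have no transfers on $\bpi_i(BSL_n)$. We then give the two counterexamples.

\subsubsection*{Inverting $2$}

\begin{thm}\label{thm:odd}
Over any field, \eqref{eq:main} is exact after inverting $2$.
\end{thm}

\begin{proof}
We may take $k=\Q$. Put $k'=\Q(\sqrt{-1})$ and invert $2$ in all sheaves. We must show that $\partial:\bpi_i(\sP_n)\to\bU_{i-1,n}$ vanishes for $i\geq3$.

\emph{Step 1: $\bpi_i(S^{2j,j})\to\bH^{2j-i}(j)$ is onto for $i\leq 2j-1$.} First work over $k'$. Apply Proposition \ref{prop:exponent} and (C2) to $\sS_m$ with $m$ large, and contract $m-j$ times. This shows that the homotopy sheaves of $\Sigma^{2j,j}f_1\one$ have finite exponent. Proposition \ref{prop:hurewicz} and the divisibility argument in the proof of Theorem \ref{thm:main} then show that $\bpi_i(\Sigma^{2j,j}\one)\to\bH^{2j-i}(j)$ is onto. Maps of spectra commute with transfers, so the same holds over $\Q$. By (C2), $\bpi_i(S^{2j,j})\to\bpi_i(\Sigma^{2j,j}\one)$ is onto for $i\leq2j-1$.

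\emph{Step 2: the remaining weights.} Put $t=\min(n,\lfloor i/2\rfloor)$. Using Step 1 and the maps $\beta^j$ as before, we see that $\partial$ vanishes on the kernel of $\bpi_i(\sP_n)\to\mathbf D=\bpi_i(\sP_t)$. By Theorem \ref{thm:main} and transfer from $k'$, this map is onto and $\mathbf D$ is an iterated extension of sheaves $\bH^a(j)$ with $a\leq0$ and $j\geq2$.

These sheaves are uniquely divisible. For $a<0$ this follows from the vanishing of $\bH^a_N(j)$ in negative degrees. For $a=0$ and $L$ finitely generated, $H^0(L,\Z(j))$ is torsion-free, and its reductions modulo $N$ embed in groups $H^0(L,\mu_N^{\otimes j})$ of bounded order, so it is divisible. By Borel's theorem, $\mathbf D$ vanishes on number fields. It remains to show that any morphism $f:\mathbf D\to\bU_{i-1,n}$ is zero. We may assume $i\geq4$, since $\sP_1=*$.

\emph{Step 3: a fixed point comparison.} For a simply connected space $\sX$, let $\sX[\frac12]$ be its localization \cite{AFH22}. Define $\sX^+(X)=\sX[\frac12](X_{k'})^{hC_2}$, and let $\sX^-$ be the fiber of $\sX[\frac12]\to\sX^+$. These functors preserve fiber sequences. The sheaf $\bpi_m(\sX^+)$ consists of the Galois invariants of $\bpi_m(\sX)$ over $k'$. In particular $\bpi_m(\sU_n^+)$ has finite exponent.

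If $\sX=\Omega^\infty E$, then $\sX^\pm=\Omega^\infty E^\pm$, where $E[\frac12]=E^+\vee E^-$ is Morel's decomposition. Indeed, $E^-$ vanishes over $k'$, while on $E^+$ transfer after restriction is multiplication by $2$. As $\rho$ is invertible on $E^-$, the fiber of $\rho^*:\Omega_{\gm}\sX^-\to\sX^-$ is trivial in this case. For $\sX=\sU_n$, this fiber is therefore the same for all the spaces $\sX_s$ of \eqref{eq:tower}, and by connectivity it is trivial. So $\mathbf R=\bpi_{i-1}(\sU_n^-)$ underlies a homotopy module on which $\rho$ is invertible. By \cite{Bac18}, $\mathbf R(X)$ is the group of locally constant functions from $X(\real)$ to a fixed abelian group. Such a function is determined by its values at closed points, so $\operatorname{Hom}(\mathbf D,\mathbf R)=0$.

Consider the exact sequence $\bpi_i(\sU_n^+)\to\mathbf R\to\bU_{i-1,n}\to\bpi_{i-1}(\sU_n^+)$. Its outer terms have finite exponent and $\mathbf D$ is divisible. So $f$ lands in the image of $\mathbf R$, and a non-zero multiple of $f$ lifts to $\mathbf R$. That multiple is zero, and hence $f=0$.
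\end{proof}

\subsubsection*{Two counterexamples at the prime $2$}

\begin{prop}\label{prop:level8}
Let $L$ be the function field of $x_1^2+\cdots+x_7^2+2=0$ over $\Q$. There is an element $x\in K_5(L)$ such that $c_4(x)$ is not divisible by $2$. Hence $\bpi_5(BSL_3)(L)\to K_5(L)/F^4$ is not surjective.
\end{prop}

\begin{proof}
The last claim follows from the first, since $c_4$ vanishes on $BSL_3$ and is divisible by $6$ on $\sW_4$.

The form $7\langle1\rangle\perp\langle2\rangle$ has non-trivial discriminant, so it is not similar to the Pfister form $8\langle1\rangle$. By the Cassels--Pfister subform theorem, $8\langle1\rangle$ stays anisotropic over $L$. Thus $\rho^3\neq0$ in $K^M_3(L)/2$. On the other hand $8\langle1\rangle$ is isotropic over $L(\sqrt2)$, so $\rho^3$ is a multiple of $\{2\}$ modulo $2$. Since $\{-1,2\}=0$ and $2\{-1\}=0$, we get $\{-1\}^4=0$ in $K^M_4(L)$.

Let $\delta$ be the integral Bockstein, and put $y=\delta(\tau^3)\in H^1(L,\Z(3))=\bpi_5(\sK_3)(L)$. It reduces to $\rho\tau^2$, so
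\[
Sq^2y=\tau\rho^3\neq0,\qquad \delta Sq^2y=\{-1\}^4=0.
\]
The only obstruction to lifting $y$ to $\bpi_5(\sW_3)(L)$ is its first slice differential, in $\bpi_4(\sW_4)(L)=K^M_4(L)$. Through the unit map, this differential factors as $H\Z\to\Sigma s_1\one=\Sigma^{2,1}H\Z/2\to\Sigma^{3,1}H\Z$. It is therefore a multiple of $\delta Sq^2$. So $y$ lifts to some $x$, and it suffices to prove that $c_4\equiv Sq^2\pr_3$ modulo $2$ on $\sW_3$.

By Ganea's theorem, the fiber of $\sW_3/\sW_4\to\sK_3$ is the join $\sW_4*\Omega\sK_3$, which is weakly cellular of weight $7$. Since $c_4$ vanishes modulo $2$ on $\sW_4$, (C1) shows that its reduction comes from $\widetilde H^8(\sK_3,\Z/2(4))$. By \cite[Corollary 3.28 and \S3.4]{Voe10}, the reduced mod $2$ motive of $\sK_3$ is a sum of motives $\Z/2(w)[m]$ with $m\geq2w\geq6$, which realize to the homology of $K(\Z,6)$. For $m\leq8$ there is just one summand with $m=6$ and one with $m=8$. So the group is $\Z/2$, generated by $Sq^2$ of the fundamental class. Finally $c_4$ is non-zero modulo $2$ on $\sW_3$, because the class $\beta^2([\mathcal O(1)]-1)$ on $\Sigma^{4,2}{\mathbb P}^2$ has $c_4$ equal to $\pm3$ times a generator.
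\end{proof}

\begin{prop}\label{prop:real}
If $L\subset\real$, then $\bpi_9(BSL_5)(L)\to K_9(L)/F^6$ is not surjective.
\end{prop}

\begin{proof}
Let $\mu\in K_9(L)$ be the image of Adams's element of order $2$ in $\pi^s_9$. Its real realization generates $\pi_9(BO)=\Z/2$ \cite{Ada66}. By \cite{Sus84b}, $K_9(\real)$ is the sum of $\Z/2\cdot\mu$ and a divisible group, $\mu$ is non-zero in $K_9(\cplx)$, and conjugation acts by $-1$ on the torsion of $K_9(\cplx)$.

Suppose $\mu=x+x'$ in $K_9(\real)$, with $x$ coming from $\sW_6$ and $x'$ from $BSL_5$. Since $\pi_9(BSO(5))=\pi_8(Sp(2))=0$ \cite{MT64}, the class $x'$ has trivial real realization, so $x'=2z'$ in $K_9(\real)$. The group $\bpi_9(\sW_6)(\cplx)$ is uniquely divisible, because the mod $N$ homotopy of $\sW_6$ over $\cplx$ starts in degree $12$. So $x=2z$ in $K_9(\cplx)$, with $z$ invariant under conjugation. Then $z+z'$ is an invariant torsion element, and $\mu=2(z+z')=0$ in $K_9(\cplx)$. This is a contradiction.
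\end{proof}

\section{The second non-stable sheaf and vector bundles on split quadrics}
From now on $k$ has characteristic $0$ and $n\geq3$. We first compute a homotopy sheaf attached to $\St=SL/SL_n$. This suffices for the classification of bundles. Together with Theorem \ref{thm:main} and one arithmetic lemma, it also gives $\bpi_{n+1}(BSL_n)$.

\subsubsection*{Removing the lowest weight}
Put $\sL=K(\Z/n!(n+1),2n+1)$. By Lemma \ref{lem:chern}, the classes $c_{n+1}$ and $\pr_{n+1}$ map the diagram $BSL_n\to BSL\leftarrow\sW_{n+1}$ to the diagram $*\to\sK_{n+1}\xleftarrow{\pm n!}\sK_{n+1}$. We obtain a map of fiber sequences
\[
(\St\to\sU_n\to\sW_{n+1})\longrightarrow(\Omega\sK_{n+1}\to\sL\to\sK_{n+1}),
\]
which restricts to the fundamental class on $\sS_{n+1}\subset\St$. Denote the sequence of fibers by $\St'\to\sU'\to\sW_{n+2}$. Then
\begin{equation}\label{eq:Uprime}
\bpi_{n+1}(\sU')=\operatorname{coker}\bigl(\K^M_{n+2}\xrightarrow{\ \sigma\ }\bpi_{n+1}(\St')\bigr).
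\end{equation}
The spaces $\St'$ and $\St$ have the same classes of weight $n+2$. Up to sign, $\sigma$ is the class of Suslin's matrix $Q_{2n+3}\to SL_{n+2}\to\St$. This matrix is defined over $\Z$, and its projection to $\sS_{n+2}$ has degree of rank $(n+1)!$ \cite[\S3]{AF14}.

Write $\upi_m$ for homotopy modules, and put $\Pi=\upi_1f_1\one$. By \cite{RSO19} and \cite[\S2]{Ron20}, $\Pi$ is generated over $\K^{MW}_*$ by the Hopf classes $\nu$, of weight $2$, and $\etop$, of weight $0$, subject to the relations
\[
\eta\nu=0,\qquad 2\etop=0,\qquad\eta^2\etop=12\nu.
\]
Moreover $\nu$ generates a copy of $\K^M_*/24$, and $\etop$ maps to $\tau$ in $\upi_1s_1\one$. Let $e$ be the order of $\pi_{2n+3}(U(n))$. Put $\mathbf B=\K^{MW}_{n+1}/(2,\eta^2)$ if $n$ is even, and $\mathbf B=0$ if $n$ is odd.

\begin{lem}\label{lem:stiefel}
There is an exact sequence, defined over $\Q$,
\[
0\longrightarrow\K^M_{n+3}/e\xrightarrow{\ \nu\ }\bpi_{n+1}(\St')\longrightarrow\K^M_{n+2}\oplus\mathbf B\longrightarrow0.
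\]
Complex realization identifies $(\K^M_{n+2}\oplus\mathbf B)_{-(n+2)}$ with $\pi_{2n+3}(SU/SU(n))$, and $\Z/e\cdot\nu$ with $\pi_{2n+4}(SU/SU(n))$.
\end{lem}

\begin{proof}
Let $\St_2=SL_{n+2}/SL_n$, and let $\St_2'$ be the fiber of $\St_2\to\Omega\sK_{n+1}$. The space $\St_2$ fibers over the suspension $\sS_{n+2}$ with fiber $\sS_{n+1}$. So it has three cells, corresponding to $\sS_{n+1}$, $\sS_{n+2}$ and their smash product. By \cite[Lemma 3.5]{AF14}, the second is attached to the first by $\epsilon=\eta$ if $n$ is odd, and by $\epsilon=0$ if $n$ is even. The third cell does not affect $\bpi_{n+1}$. Since $n+1\leq2n-2$, (C2) gives
\[
\bpi_{n+1}(\St'_2)=\bpi_{n+1}\bigl(\Sigma^{2n+1,n+1}f_1(\one/\epsilon)\bigr).
\]
The fiber sequence $\St_2'\to\St'\to SL/SL_{n+2}$ shows that $\bpi_{n+1}(\St')$ is the quotient of this sheaf by $\K^{MW}_{n+3}\cdot\alpha$. Here $\alpha$ is the class of weight $n+3$ that attaches $\sS_{n+3}$.

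Suppose $n$ is even. Then $\bpi_{n+1}(\St_2')$ is the sum of the relevant component of $\Pi$ and of $\K^{MW}_{n+2}\cdot g$, where $g$ is the second cell. By \cite[Lemma 3.5]{AF14} again, $\alpha=m\nu+\eta g$ for some integer $m$. The kernel of $\eta$ on $\K^{MW}_{n+3}$ consists of the multiples of $h$. So we get the stated sequence, with $e'=\gcd(24,2m)$ in place of $e$.

Suppose $n$ is odd. Map the cofiber sequence $\Sigma^{1,1}\one\to f_1\one\to f_1(\one/\eta)$ to its first slice $\Sigma^{1,1}H\Z\to\Sigma^{1,1}H\Z/2\to\Sigma^{2,1}H\Z$. The map $\upi_1\one\to\upi_1\widetilde H\Z=\upi_1H\Z$ is onto, as $J$ is $1$-connective; in particular $\upi_0f_1\one\subset\K^{MW}_*$. Suppressing weights, we obtain a map from the first of the following exact sequences to the second:
\[
\begin{array}{ccccccccc}
\upi_1\one&\xrightarrow{\ \eta\ }&\Pi&\longrightarrow&\upi_1f_1(\one/\eta)&\longrightarrow&h\K^{MW}_*&\longrightarrow&0,\\[2pt]
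\upi_1H\Z&\longrightarrow&\upi_1H\Z/2&\longrightarrow&\K^M_*&\longrightarrow&2\K^M_*&\longrightarrow&0.
\end{array}
\]
It is an isomorphism on the right. By the presentation, $\Pi/\eta\Pi=\K^M_*/12\cdot\nu\oplus\upi_1H\Z/2$. The map $\upi_1\one\to\Pi/\eta\Pi$ kills the image of $\Pi$ and the multiples of $h$. It therefore factors through $(\upi_1H\Z)/2$, which injects into $\upi_1H\Z/2$. Hence $\upi_1f_1(\one/\eta)$ is an extension of $\K^M_*$ by $\K^M_*/12\cdot\nu$. A lift $g$ of the generator of $\K^M_*$ has degree $h$ on the second cell. For weight reasons $\alpha=m\nu$ for some integer $m$, and we get the stated sequence with $e'=\gcd(12,m)$.

It remains to compare with topology. If $n$ is odd, the groups $\pi_{2n+3}$ and $\pi_{2n+4}$ of $SU(n+2)/SU(n)$ are $\Z\cdot g$ and $\Z/12\cdot\nu$. If $n$ is even, they are $\Z\cdot g\oplus\Z/2\cdot\eta\etop$ and $\Z/24\cdot\nu\oplus\Z/2\cdot\eta g$. The next cell is attached by the realization of $\alpha$. This proves the claim on $\pi_{2n+3}$ and gives $\pi_{2n+4}(SU/SU(n))=\Z/e'$. The latter group is $\pi_{2n+3}(U(n))$, so $e'=e$.
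\end{proof}

\subsubsection*{Vector bundles one below the critical rank}

\begin{thm}\label{thm:bundles}
For any field $k$ of characteristic $0$ and any $n\geq3$, there is an exact sequence
\[
0\longrightarrow k^\times/(k^\times)^e\longrightarrow\mathscr V^o_n(Q_{2n+3})\longrightarrow\pi_{2n+2}(U(n))\longrightarrow0.
\]
\end{thm}

\begin{proof}
By \cite[\S4]{AF14} and \cite{AHW18}, the middle term is $\bpi_{n+1,n+2}(BSL_n)(k)$. Since $(\K^Q_{n+1})_{-(n+2)}=0$ and $(\K^Q_{n+2})_{-(n+2)}=\Z$, this is the quotient of $\bpi_{n+1,n+2}(\St)(k)$ by $\Z\sigma$. By Lemma \ref{lem:stiefel}, $\bpi_{n+1,n+2}(\St)(k)$ is an extension of $\pi_{2n+3}(SU/SU(n))$ by $k^\times/(k^\times)^e$. The class $\sigma$ realizes to the image of a generator of $\pi_{2n+3}(SU)$. That image has infinite order, and the quotient by it is $\pi_{2n+2}(U(n))$.
\end{proof}

\subsubsection*{The sheaf $\bpi_{n+1}(BSL_n)$}
Put $d=(n+1)!$ if $n$ is even, and $d=(n+1)!/2$ if $n$ is odd. Both $4$ and $e$ divide $d$. By Lemma \ref{lem:stiefel} over $\Q$, we can write
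\begin{equation}\label{eq:sigma}
\sigma=d\,g+[u]\nu,\qquad u\in\Q^\times.
\end{equation}
For even $n$ there is no term $\eta\etop$, since otherwise $\pi_{2n+2}(U(n))$ would be cyclic.

\begin{lem}\label{lem:torsion}
If $k$ is non-exceptional, then $\sigma$ vanishes on the $d$-torsion subsheaf of $\K^M_{n+2}$.
\end{lem}

\begin{proof}
Fix a prime $p$, and let $e_p$ and $N$ be the $p$-parts of $e$ and $d$. We first show that $e_p$ divides $v_q(u)$ for every prime $q\neq p$. Let $R$ be the strict henselization of $\Z$ at $q$, with fraction field $K$. We use the $p$-complete stable \'etale realization, which is monoidal and compatible with base change \cite{Bac21}. The realization of the finite cellular spectrum $\Sigma^{-2n-3,-n-2}\Sigma^\infty(SL_{n+3}/SL_n)$ is constant over $R$. Its value $T$ has $\pi_1T=\Z/e_p\cdot\nu$, by Lemma \ref{lem:stiefel}. The Galois group of $K$ has the mod $p$ cohomology of a circle, so the sections over $K$ are $T\vee\Sigma^{-1}T$. Projection to the second summand defines a homomorphism
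\[
\bpi_{n+1,n+2}(\St)(\Q)\longrightarrow\Z/e_p.
\]
It kills $\sigma$, which is defined over $R$, and it kills $d\,g$, because $e\mid d$. Since $[u]$ realizes to the Kummer class of $u$, it sends $[u]\nu$ to $v_q(u)$ times a generator. The claim now follows from \eqref{eq:sigma}. Thus $u=\pm p^sv^{e_p}$ with $s\in\Z$ and $v\in\Q^\times$.

We may assume that $k$ is basic. The $N$-torsion of $\K^M_{n+2}$ is a quotient of $\bH^{n+1}_N(n+2)$. By Lemma \ref{lem:generation}, it suffices to show that $[\zeta]\sigma=0$ for every field $L/k$ and every $\zeta\neq1$ in $\mu_N(L)$. We have $d[\zeta]=0$ in $K^{MW}_1(L)$, since $\zeta^d=1$ and $4W(L)=0$. So $[\zeta]\sigma=\{\zeta,u\}\nu$, and we must check that $\{\zeta,u\}\in eK_2(L)$.

The symbol $\{\zeta,v^{e_p}\}$ is divisible by $e$, because $\{\zeta,v\}$ is $p$-primary torsion. The integer $p$ is a product of elements $1-\zeta^a$ with $a$ prime to $p$, so $\{\zeta,p\}=0$ by the Steinberg relation. Finally $\{\zeta,-1\}=0$. This is clear for odd $p$, and it is Lemma \ref{lem:basic} for $\zeta=-1$. In the remaining case $-1$ is an even power of $\zeta$, while $\{\zeta,\zeta\}$ is killed by $2$.
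\end{proof}

\begin{thm}\label{thm:second}
Suppose $k$ is non-exceptional of characteristic $0$ and $n\geq3$. There are exact sequences
\begin{gather*}
0\longrightarrow\bU_{n+1,n}\longrightarrow\bpi_{n+1}(BSL_n)\longrightarrow\K^{\mathrm{ind}}_{n+1}\longrightarrow0,\\
0\longrightarrow\bpi_{n+1}(\sU')\longrightarrow\bU_{n+1,n}\longrightarrow\mathcal H^n_{\et}(\mu_{n!}^{\otimes(n+1)})\longrightarrow0,\\
0\longrightarrow\K^M_{n+3}/e\longrightarrow\bpi_{n+1}(\sU')\longrightarrow\K^M_{n+2}/d\oplus\mathbf B\longrightarrow0.
\end{gather*}
For even $n$, the sheaf $\mathbf B$ is an extension of $\K^M_{n+1}/2$ by $\K^M_{n+2}/2$. In particular Theorem \ref{intro:second} holds.
\end{thm}

\begin{proof}
The first sequence is \eqref{eq:main} for $i=n+1$. The third follows by the snake lemma from \eqref{eq:Uprime}, \eqref{eq:sigma} and Lemmas \ref{lem:stiefel} and \ref{lem:torsion}.

For the second, we must show that $\bpi_i(\sU_n)\to\bpi_i(\sL)$ is onto for $i=n+1$ and $i=n+2$. The group $\bpi_{n,n+1}(\St)(k)$ is $\Z$ for odd $n$ and $GW(k)$ for even $n$. The boundary of $\beta^{n+1}$ in it has rank $\pm n!$ and is killed by $\eta$. For even $n$ it is therefore $\pm\frac{n!}2h$, which equals $\pm n!$ because $4\mid n!$ and $4=2h$. So in both cases the bottom cell $\sS_{n+1}\to\sU_n$ extends over the cofiber $\sS_{n+1}/n!$. The composite $\sS_{n+1}/n!\to\sL$ is determined by its restriction to $\sS_{n+1}$, so it stabilizes to a suspension of $\one/n!\to H\Z/n!$. This map is onto on the relevant homotopy sheaves by Proposition \ref{prop:hurewicz}. By (C2), stabilization is onto on $\bpi_i(\sS_{n+1}/n!)$ for $i\leq2n-1$, and $n+2\leq2n-1$.

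Finally, $\K^{MW}_{n+1}/\eta^2$ is an extension of $\K^M_{n+1}$ by $\mathbf I^{n+2}/\mathbf I^{n+3}=\K^M_{n+2}/2$. The $2$-torsion of $\K^M_{n+1}$ is $\{-1\}\K^M_n$, and it lifts to $2$-torsion because $2[-1]=0$. So the extension stays exact modulo $2$, which is the claim on $\mathbf B$.
\end{proof}

\end{document}
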